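\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\bbQ}{{\mathbb Q}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\id}{{\mathrm{id}}}
\newcommand{\op}{{\mathrm{op}}}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\hocolim}{hocolim}

\newtheorem{thm}{Theorem}[section]
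\newtheorem*{thm*}{Theorem}
\newtheorem*{prop*}{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Products with Calabi-Yau manifolds]{Semiorthogonal decompositions and autoequivalences for products with Calabi-Yau manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The derived category of a Calabi-Yau manifold $X$ has no non-trivial semiorthogonal decomposition. We show that this property is not stable under products. In every sufficiently large dimension we find a simply connected strict Calabi-Yau manifold $X$ and a toric Fano variety $Y$ such that $D^b(Y\times X)$ has a semiorthogonal decomposition which is not induced from $Y$. If $Y$ is allowed to be any smooth projective variety, every geometric universal phantom is a component of such a decomposition, with $X$ fixed. We deduce that the exterior products of autoequivalences of $D^b(X)$ form a subgroup of infinite index in the group of autoequivalences of $D^b(X\times X)$.
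\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
{\small \tableofcontents }

\section*{Introduction}
The purpose of this paper is to decide whether the derived category of a Calabi-Yau manifold $X$ remains indecomposable after multiplication by another variety. More precisely, we ask whether for every smooth projective variety $Y$ all admissible subcategories of $D^b(Y\times X)$ are \emph{induced from $Y$}, that is, of the form $\cB_0\otimes D^b(X)$ with $\cB_0\subset D^b(Y)$ admissible.

When $Y$ is a point the answer is affirmative, by Serre duality and an observation of Bridgeland \cite[Example 3.2]{Bri99}. Kawatani and Okawa \cite{KO15} extended this indecomposability to all varieties with globally generated canonical bundle.

For arbitrary $Y$ the problem was first studied by Pirozhkov \cite{Pir23}, who proved that the answer is affirmative whenever $X$ is finite over an abelian variety. In particular it is so for abelian varieties, one of the three kinds of factors in the Beauville-Bogomolov decomposition. He obtains this from a stronger property, which concerns all categories linear and proper over $X$. The stronger property fails as soon as $X$ contains a smooth rational curve \cite[Corollary 2.15 and Example 2.16]{Pir23}, but its failure produces no decomposition of a product. As far as we know, the question for products had not been decided for any simply connected Calabi-Yau manifold of positive dimension.

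There is a parallel question for autoequivalences. On a product of abelian varieties, homomorphisms between the factors give Fourier-Mukai transforms which mix them \cite{Or02}, and the mixing is visible in cohomology. Simply connected factors admit no such construction. For them, results of Huybrechts and Nieper-Wisskirchen \cite{HN11} and of Leijnse \cite{Lei26} show that equivalences between products of hyperk\"ahler manifolds preserve cohomological invariants of the individual factors. One may therefore ask whether every autoequivalence of a product of two simply connected irreducible Calabi-Yau manifolds is an exterior product, up to exchanging the factors.

We answer both questions in the negative. Our manifolds are strict Calabi-Yau hypersurfaces of large dimension in Fano varieties, and the subcategories that we construct are \emph{universal phantoms} in the sense of Gorchinskiy and Orlov \cite{GO13}: the class of their identity functor in K-theory is zero.

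The argument runs as follows. Let $X$ be an anticanonical divisor in a Fano variety $Z$ and let $\cW\subset D^b(Z)$ be admissible. The failure of restriction from $\cW$ to $X$ to be fully faithful is measured by the Serre functor $S_\cW$. Hence a subcategory $\cB$ of a tensor product $\cA\otimes\cW$ embeds in $\cA\otimes D^b(X)$ provided that
$$\RHom\big(\cB,(\id\otimes S_\cW)\cB\big)=0\, .$$
A single object with this property is easy to find. The inclusion of a phantom $\cW_1\subset\cW$, regarded as an object of $\cW_1^\op\otimes\cW$, has it because $\cW_1$ has no Hochschild homology. However, its endomorphism algebra is the Hochschild cohomology of $\cW_1$, which is never one-dimensional, so this object is not exceptional. We glue two such objects in such a way that their superfluous endomorphisms cancel. This requires a supply of bimodules with prescribed Hochschild cohomology, which comes from our first key result. We write $\cU_m$ for the derived category of representations of the commutative $m$-dimensional cube, and $\lambda(K)=\RHom(\id,K)$ for an endofunctor $K$.

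\begin{prop*}[Proposition \ref{p:augmentation}]
For some $m$ there is an admissible subcategory $\cJ\subset\cU_{2m}$ with $\HH_\bullet(\cJ)=0$ and the following property. In the idempotent completion of $\End(\cJ)/\ker\lambda$ there is a morphism $\varepsilon\colon\id\to\kappa$ such that $\lambda(\kappa)$ is one-dimensional and is spanned by the image of $1\in\HH^0(\cJ)$.
\end{prop*}

The object $\kappa$ exists only as a direct summand. After tensoring with the identity functor of a universal phantom, the obstruction to lifting direct summands vanishes by a theorem of Thomason \cite{Tho97}. Treating the vanishing of the class of the identity as the vanishing of a finiteness obstruction is an idea of Efimov \cite{Efi23}, who embedded phantoms in categories with a full exceptional collection. Here it leads to the second key result.

\begin{prop*}[Proposition \ref{p:embedding}]
Let $\cW=\cU_{4m+1}$. For every universal phantom $\cB$ there are a smooth and proper category $\cA$ and a fully faithful functor $E\colon\cB\to\cA\otimes\cW$ such that $\RHom(Eb,(\id\otimes S_\cW)Eb')=0$ for all $b,b'\in\cB$.
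\end{prop*}

To state the geometric consequences, let $\Sigma$ be the blow-up of $\bbP^2$ at a point. We say that $X$ is a \emph{Calabi-Yau hypersurface of level $N\geq2$} if it is a smooth anticanonical divisor in $\Sigma^N\times Z_0$, where $Z_0$ is a Fano manifold or a point. Such an $X$ is simply connected and $H^i(X,\cO_X)=0$ for $0<i<\dim X$. Taking $Z_0=\bbP^r$ gives examples in every dimension at least $2N-1$.

\begin{thm*}[Theorem \ref{t:SOD}]
There is an integer $N_0$ such that the following holds for every Calabi-Yau hypersurface $X$ of level $N\geq N_0$. For every universal phantom $\cB$ in the derived category of a smooth projective variety, there are a smooth projective variety $Y$ and an admissible subcategory of $D^b(Y\times X)$ which is equivalent to $\cB$ and is not induced from $Y$. For a suitable $\cB$ one can take $Y=\Sigma^{N_0}$.
\end{thm*}

\begin{thm*}[Theorem \ref{t:Aut}]
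Let $X$ and $X'$ be Calabi-Yau hypersurfaces of level at least $N_0$. There is an autoequivalence $T$ of $D^b(X'\times X)$ which acts trivially on K-theory and on cohomology, and no non-zero power of which is an exterior product of autoequivalences. In particular, the exterior products form a subgroup of infinite index in $\Aut D^b(X'\times X)$.
\end{thm*}

We have not computed $N_0$. Our method does not decide the two questions for K3 surfaces, hyperk\"ahler manifolds or Calabi-Yau threefolds.

The paper is arranged as follows. Section 1 collects the facts on gluing and localization that we need and gives the criterion for restriction to an anticanonical divisor (Proposition \ref{p:restriction}). In Section 2 we recall Krah's phantom and, as an auxiliary step, place it in a category $\cU_m$. Section 3 contains the proofs of the two key results. In Section 4 we apply them, first to semiorthogonal decompositions (Theorem \ref{t:SOD}) and then to autoequivalences (Theorem \ref{t:Aut}).

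\subsubsection*{Conventions}
The ground field $\Bbbk$ is $\bbQ$ or $\bbC$. Varieties are smooth, projective and connected, and they are complex unless otherwise stated. A category is a small, pretriangulated, idempotent complete dg category over $\Bbbk$. Functors, functor categories and tensor products are taken in the Morita homotopy theory of dg categories \cite{To07}, so that $D^b(Y)\otimes D^b(X)\simeq D^b(Y\times X)$ and functors between derived categories of varieties are the same as kernels. An \emph{embedding} is a fully faithful functor, and \emph{saturated} means smooth and proper. We write $\langle\cA_1,\cA_2\rangle$ for a semiorthogonal decomposition with $\RHom(\cA_2,\cA_1)=0$. Complexes of vector spaces are identified with their cohomology.

\section{Gluing, localization and restriction}
We begin with some standard properties of saturated categories, for which the reader may consult \cite{To07,TV07,Or16,Kuz09}.

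If $\cA$ and $\cB$ are saturated, then $\Fun(\cA,\cB)\simeq\cA^\op\otimes\cB$ is saturated and every functor $F\colon\cA\to\cB$ has a left adjoint $F^L$ and a right adjoint $F^R$. Thus the image of an embedding is admissible. Conversely, an admissible subcategory of a saturated category is saturated. Every saturated category has a Serre functor, and $S_{\cA\otimes\cB}\simeq S_\cA\otimes S_\cB$. Tensor products preserve embeddings and semiorthogonal decompositions.

Put $\End(\cA)=\Fun(\cA,\cA)$ and define
$$\lambda\colon\End(\cA)\to\Perf\Bbbk\, ,\qquad \lambda(K)=\RHom(\id_\cA,K)\, .$$
The Hochschild cohomology and homology of $\cA$ are $\HH^\bullet(\cA)=\lambda(\id_\cA)$ and $\HH_\bullet(\cA)=\lambda(S_\cA)$. One has the K\"unneth formula $\lambda(K\otimes K')\simeq\lambda(K)\otimes\lambda(K')$, and Hochschild homology is additive in semiorthogonal decompositions.

\begin{defin}
A \emph{universal phantom} is a non-zero saturated category $\cB$ such that $[\id_\cB]=0$ in $K_0(\End(\cB))$.
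\end{defin}

For admissible subcategories of derived categories of varieties this is the notion of \cite{GO13}, see Proposition 4.4 there. The action of a functor on $K_0$ and on $\HH_\bullet$ depends only on its class, so both groups vanish for a universal phantom.

\begin{lem}\label{l:transport}
Let $\alpha\colon\cA\to\cB$ be an embedding of saturated categories. There are isomorphisms
$$\RHom(\alpha,\alpha K)\simeq\lambda(K)\simeq\lambda(\alpha K\alpha^L)\, ,$$
natural in $K\in\End(\cA)$. For $K=\id_\cA$, the element $1\in\HH^0(\cA)$ corresponds to the identity of $\alpha$ and to the unit $\id_\cB\to\alpha\alpha^L$. Moreover $\RHom(\alpha,S_\cB\alpha)\simeq\HH_\bullet(\cA)$.
\end{lem}
\begin{proof}
Composition with $\alpha$ on the left is fully faithful. So is composition with $\alpha^L$ on the right, because the counit $\alpha^L\alpha\to\id_\cA$ is invertible. Since $\lambda(\alpha K\alpha^L)\simeq\RHom(\alpha^L,K\alpha^L)$ by adjunction, the first assertions follow. The last one follows from $\alpha^RS_\cB\alpha\simeq S_\cA$.
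\end{proof}

Given a functor $G\colon\cA_2\to\cA_1$ between saturated categories, the \emph{gluing} of $\cA_1$ and $\cA_2$ along $G$ is the category $\cA$ of triples $a=(a_1,a_2,\varphi\colon a_1\to Ga_2)$. Its morphisms are computed by the triangle
\begin{equation}\label{e:gluing}
\RHom(a,a')\to\RHom(a_1,a_1')\oplus\RHom(a_2,a_2')\xrightarrow{\ \partial\ }\RHom(a_1,Ga_2')\, ,
\end{equation}
where $\partial(f_1,f_2)=\varphi'f_1-G(f_2)\varphi$. The category $\cA$ is saturated, and the triangles $(0,a_2,0)\to a\to(a_1,0,0)$ give a decomposition $\cA=\langle\cA_1,\cA_2\rangle$. Every semiorthogonal decomposition of a saturated category into two components arises in this way. For any saturated $\cW$, the category $\cA\otimes\cW$ is the gluing along $G\otimes\id_\cW$. If $\alpha_i\colon\cA_i\to\cA_i'$ are embeddings, then \eqref{e:gluing} shows that $\cA$ embeds in the gluing of $\cA'_1$ and $\cA'_2$ along $\alpha_1G\alpha_2^L$.

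By a \emph{localization} we mean the canonical functor $q\colon\cT\to\overline\cT$ from a category to the idempotent completion of its dg quotient by a thick subcategory. A tensor product of localizations is a localization, by \cite[Proposition 1.6.3]{Dri04}.

\begin{lem}\label{l:lifting}
Let $\cB$ be a universal phantom and let $q\colon\cT\to\overline\cT$ be a localization. Let $x\in\cT$ and let $\bar\gamma\colon qx\to\overline\Gamma$ be a morphism in $\overline\cT$. Then there are a morphism $\gamma\colon\id_\cB\boxtimes x\to\Gamma$ in $\End(\cB)\otimes\cT$ and an isomorphism $(\id\otimes q)\Gamma\simeq\id_\cB\boxtimes\overline\Gamma$ which identifies $(\id\otimes q)\gamma$ with $\id_\cB\boxtimes\bar\gamma$.
\end{lem}
\begin{proof}
The essential image of $\id\otimes q$ is a Verdier quotient of $\End(\cB)\otimes\cT$, and it is dense in $\End(\cB)\otimes\overline\cT$. By \cite[Theorem 2.1]{Tho97}, a strictly full dense triangulated subcategory contains every object whose class in $K_0$ is zero. The class of $\id_\cB\boxtimes\overline\Gamma$ is zero, being the image of $[\id_\cB]$ under the exact functor $-\boxtimes\overline\Gamma$. Hence this object is isomorphic to the image of some $\Gamma_0$. The morphism $\id_\cB\boxtimes\bar\gamma$ is then represented by a fraction $\id_\cB\boxtimes x\xrightarrow{\gamma}\Gamma\leftarrow\Gamma_0$ whose second arrow becomes invertible in the quotient.
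\end{proof}

We close the section with the criterion that connects these constructions with Calabi-Yau manifolds.

\begin{prop}\label{p:restriction}
Let $j\colon X\hookrightarrow Z$ be a smooth anticanonical divisor. Let $w\colon\cW\to D^b(Z)$ and $E\colon\cB\to\cA\otimes\cW$ be embeddings of saturated categories, and assume that
\begin{equation}\label{e:vanishing}
\RHom\big(Eb,(\id_\cA\otimes S_\cW)Eb'\big)=0\quad\text{for all } b,b'\in\cB\, .
\end{equation}
Then $(\id_\cA\otimes j^\ast w)\circ E\colon\cB\to\cA\otimes D^b(X)$ is an embedding.
\end{prop}
\begin{proof}
The sequence $0\to\omega_Z\to\cO_Z\to\cO_X\to0$ gives a triangle of functors $S_{D^b(Z)}[-\dim Z]\to\id\to j_\ast j^\ast$ whose second arrow is the unit. Composing with $w^R$ and $w$ we obtain a triangle
$$S_\cW[-\dim Z]\to\id_\cW\to(j^\ast w)^R(j^\ast w)\, .$$
Tensor it with $\id_\cA$, evaluate at $Eb'$ and apply $\RHom(Eb,-)$. The first term vanishes by \eqref{e:vanishing}, so the second arrow becomes an isomorphism.
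\end{proof}

\section{Phantoms and representations of posets}
The construction of Section 3 starts from one phantom inside a category whose Hochschild cohomology is one-dimensional. In this section we provide it, working over $\Bbbk=\bbQ$.

\subsection{Krah's phantom}
Let $S$ be the blow-up of $\bbP^2_\bbC$ at ten general points. Krah \cite[Theorem 1.1]{Kra24} found an exceptional collection of line bundles $L_1,\dots,L_{13}$ on $S$ which is not full. In the course of the proof he shows that $H^0(S,L_i^{-1}\otimes L_j)=0$ for all $i\neq j$. We need the following form of his result.

\begin{prop}\label{p:Krah}
There is a universal phantom $\cP$ over $\bbQ$ which is admissible in a saturated category with a full exceptional collection, and which satisfies $\HH^0(\cP)=\bbQ$ and $\HH^i(\cP)=0$ for $i<0$.
\end{prop}
\begin{proof}
The exceptionality of the collection and the vanishing just recalled are Zariski open conditions on the ten points. We may therefore choose rational points, and $S$ and the $L_i$ are then defined over $\bbQ$. Let $\alpha\colon\cP\to D^b(S)$ be the inclusion of the orthogonal complement of the collection, over $\bbQ$.

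As the $L_i$ are line bundles on a surface with no morphisms of degree zero between them, the pseudoheight of the collection is at least $2$, and hence so is its height $h$ \cite[Lemma 4.5]{Kuz15}. By the main result of \cite{Kuz15}, the restriction $\HH^i(S)\to\HH^i(\cP)$ is bijective for $i\leq h-2$; this may be checked over $\bbC$. We get the assertion on $\HH^{\leq0}(\cP)$, and in particular $\cP\neq0$.

The category $D^b(S)$ has a full exceptional collection of length $13$. It follows that $K_0(\cP)=0$ and that $K_0(\End(D^b(S)))$ acts faithfully on $K_0(S)\simeq\bbZ^{13}$. Thus $[\alpha\alpha^L]=0$. Applying $K\mapsto\alpha^LK\alpha$ we obtain $[\id_\cP]=0$.
\end{proof}

\subsection{Exceptional collections and cubes}
For a finite poset $P$ let $\Rep(P)$ be the category of homotopy coherent diagrams $P\to\Perf\Bbbk$, that is, the bounded derived category of finite-dimensional representations of $P$. We put
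$$\cU_m=\Rep(\{0<1\}^m)\simeq\cU_1^{\otimes m}\, .$$
Here $\cU_1=\langle u_1,u_2\rangle$ is generated by an exceptional pair with $\RHom(u_1,u_2)=\Bbbk$. One has $\HH^\bullet(\cU_1)=\Bbbk$, and therefore
\begin{equation}\label{e:HHcube}
\HH^\bullet(\cU_m)=\Bbbk\, .
\end{equation}
Note also that $\cU_m^\op\simeq\cU_m$ and that $\cU_m$ embeds in $\cU_{m+1}$.

The next two statements are a finite and linear version of the principle that every homotopy theory is a localization of a poset, for which see Barwick and Kan \cite{BK12}.

\begin{lem}\label{l:chains}
Let $M\in\Rep(P^\op)$. There are an integer $r$ and a finite pointed simplicial complex with pointed subcomplexes $\Theta_x$, $x\in P$, such that $\Theta_y\subset \Theta_x$ for $x\leq y$ and $M[r]$ is isomorphic to the diagram of reduced chains $x\mapsto\widetilde C_\bullet(\Theta_x,\bbQ)$.
\end{lem}
\begin{proof}
For $y\in P$ let $h_y$ be the $P^\op$-diagram of spectra equal to the sphere spectrum on $\{x\leq y\}$ and to zero elsewhere. Let $\mathcal S$ be the triangulated category generated by the $h_y$. The graded group of maps from $h_y$ to $h_z$ consists of the stable homotopy groups of spheres if $y\leq z$, and it is zero otherwise. By Serre's finiteness theorem and the five lemma, the functor of rational chains $\mathcal S\to\Rep(P^\op)$ becomes bijective on morphisms after tensoring with $\bbQ$. The cone of a morphism in $\Rep(P^\op)$ does not change when the morphism is multiplied by a non-zero integer, so the essential image of this functor is closed under cones. It contains the indecomposable projectives, and hence it contains $M$.

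By the Freudenthal suspension theorem, a sufficiently high suspension of any object of $\mathcal S$ comes from a diagram of pointed spaces with finitely many cells. In other words, it comes from a finite pointed cell complex whose cells are labelled by elements of $P$, where $\Theta_x$ is the union of the base point and the cells with label $\geq x$, and where a cell with label $y$ is attached to $\Theta_y$. Simplicial approximation of the successive attaching maps completes the proof.
\end{proof}

\begin{lem}\label{l:cube}
Every saturated category $\cE$ over $\bbQ$ with a full exceptional collection embeds in $\cU_m$ for some $m$.
\end{lem}
\begin{proof}
A finite poset $P$ is a full subposet of $\{0<1\}^{|P|}$ via $x\mapsto\{y\leq x\}$, and left Kan extension along this inclusion is fully faithful. So it suffices to embed $\cE$ in some $\Rep(P)$. We use induction on the length of the collection, the case of length one being clear.

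Write $\cE=\langle\cE',\Perf\bbQ\rangle$. Passing to the left adjoint of the gluing functor, we see that $\cE$ is the category of triples $(F,v,\mu(F)\to v)$ for some functor $\mu\colon\cE'\to\Perf\bbQ$. Shifting $\mu$ does not change this category. By induction $\cE'\subset\Rep(P)$. After adjoining a greatest element $\infty$ to $P$ and extending by zero, which is a right Kan extension, we may assume that $F(\infty)=0$ for all $F\in\cE'$.

Since $\cE'$ is admissible, $\mu$ extends to $\Rep(P)$, and so it is the derived tensor product $M\otimes_P-$ with some $M\in\Rep(P^\op)$. By Lemma \ref{l:chains} we may take $M=\widetilde C_\bullet(\Theta_-,\bbQ)$. The unreduced chains differ from the reduced ones by the constant diagram, whose tensor product with $F$ is $F(\infty)$. Thus $\mu\simeq C_\bullet(\Theta_-,\bbQ)\otimes_P-$ on $\cE'$.

Let $Q$ be the set of pairs $(x,\tau)$, where $x\in P$ and $\tau$ is a simplex of $\Theta_x$, with the product order. Let $f\colon Q\to P$ be the projection. Evaluating on projectives, one sees that $\hocolim_Qf^\ast(-)$ is the tensor product with the diagram of chains of the posets $f^{-1}(P_{\geq x})$. The map $(y,\tau)\mapsto\tau$ from $f^{-1}(P_{\geq x})$ to the poset of simplices of $\Theta_x$ is natural in $x$. It is a homotopy equivalence, since it has the left adjoint $\tau\mapsto(x,\tau)$. Therefore $\mu\simeq\hocolim_Qf^\ast(-)$ on $\cE'$.

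Now order $P'=Q\sqcup P\sqcup\{\ast\}$ by the given orders on $Q$ and $P$, together with the relations $z<x$ for $z\in Q$ and $x\geq f(z)$, and $z<\ast$ for all $z\in Q$. An object of $\Rep(P')$ consists of $F'\in\Rep(Q)$, $F\in\Rep(P)$ and $v\in\Perf\bbQ$, with morphisms $F'\to f^\ast F$ and $\hocolim_QF'\to v$. The objects for which $F\in\cE'$ and the first morphism is invertible form a full subcategory equivalent to $\cE$.
\end{proof}

\begin{cor}\label{c:seed}
There are an integer $m\geq1$ and an embedding $i\colon\cP\to\cU_m$.\qed
\end{cor}

We fix $m$ and $i$ from now on, and keep the same notation after extending scalars to $\bbC$.

\section{Phantoms and partial Serre functors}
In this section $\Bbbk$ is $\bbQ$ or $\bbC$. Our goal is to construct embeddings which satisfy \eqref{e:vanishing}.

\subsection{An augmentation of Hochschild cohomology}
Put $\cU=\cU_m$ and write $\cU=\langle\cP,\cQ\rangle$. Let $\cV=\cU\otimes\cU=\cU_{2m}$ and consider the admissible subcategory
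$$\cJ=\langle\cP\otimes\cP,\ \cP\otimes\cQ,\ \cQ\otimes\cP\rangle\subset\cV\, .$$
It contains both $\cP\otimes\cU$ and $\cU\otimes\cP$. We denote by $\iota\colon\cJ\to\cV$ the inclusion, and we set $R=\HH^\bullet(\cJ)$ and $\cT=\End(\cJ)$. Let $q\colon\cT\to\overline\cT$ be the localization with respect to the subcategory of objects $K$ with $\lambda(K)=0$. The functor $\lambda$ factors through $\overline\cT$, and a morphism of $\cT$ which is inverted by $\lambda$ is invertible in $\overline\cT$. We omit $q$ from the notation.

\begin{prop}\label{p:augmentation}
One has $\HH_\bullet(\cJ)=0$. Moreover, there is a morphism $\varepsilon\colon\id_\cJ\to\kappa$ in $\overline\cT$ such that $\lambda(\kappa)$ is one-dimensional and is spanned by the image of $1\in R$.
\end{prop}
\begin{proof}
The first assertion follows from $\HH_\bullet(\cP)=0$ by additivity and the K\"unneth formula.

Let $R_0=\HH^\bullet(\cP)$ and choose a non-zero element $\sigma\in R_0$ of the highest possible degree $d$. By Proposition \ref{p:Krah}, the multiplication $m_\sigma\colon R_0\to R_0$ has rank one, with image $\Bbbk\sigma$. Choose a linear map $\psi\colon R_0\to R_0$ of degree $-d$ with $\psi(\sigma)=1$. Then $m_\sigma\psi m_\sigma=m_\sigma$.

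Let $\beta\colon\cP\otimes\cP\to\cJ$ be the inclusion and let $\Pi=\beta\beta^L\in\cT$. The classes $\sigma\otimes1$ and $1\otimes\sigma$ in $\HH^\bullet(\cP\otimes\cP)$ induce endomorphisms $\sigma_1$ and $\sigma_2$ of $\Pi$ of degree $d$, which commute up to sign. By Lemma \ref{l:transport} we have $\lambda(\Pi)\simeq R_0\otimes R_0$, and $\sigma_1$, $\sigma_2$ act on this space by multiplication.

We claim that in $\overline\cT$ the object $\Pi$ has endomorphisms $\psi_1$ and $\psi_2$ of degree $-d$ such that
\begin{equation}\label{e:relations}
\sigma_1\psi_1\sigma_1=\sigma_1\, ,\qquad\sigma_2\psi_2\sigma_2=\sigma_2\, ,\qquad\sigma_1\psi_2=\pm\psi_2\sigma_1\, .
\end{equation}
Indeed, since $\lambda(ii^L)\simeq R_0$ there is an evaluation morphism $R_0\otimes\id_\cU\to ii^L$ in $\End(\cU)$. It intertwines $m_\sigma\otimes1$ with $i\sigma i^L$, and by \eqref{e:HHcube} it is inverted by $\lambda$. Let $\beta'\colon\cP\otimes\cU\to\cJ$ be the inclusion, so that $\beta=\beta'(\id_\cP\otimes i)$, and put $\Pi'=\beta'\beta'^L$. Applying the functor $K\mapsto\beta'(\id_\cP\otimes K)\beta'^L$ to the evaluation morphism we obtain a morphism
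$$R_0\otimes\Pi'\to\Pi\, .$$
By Lemma \ref{l:transport} and the K\"unneth formula it is inverted by $\lambda$, so it is an isomorphism in $\overline\cT$. Under this isomorphism $\sigma_2$ corresponds to $m_\sigma\otimes1$, whereas $\sigma_1$ corresponds to $1\otimes\sigma'$, where $\sigma'$ is the endomorphism of $\Pi'$ induced by $\sigma\otimes1\in\HH^\bullet(\cP\otimes\cU)$. Hence $\psi_2=\psi\otimes1$ satisfies the last two relations in \eqref{e:relations}. The same argument with $\cU\otimes\cP$ in place of $\cP\otimes\cU$ gives $\psi_1$.

We do not know that $\psi_1$ and $\psi_2$ commute, but this is not needed. For $s=\sigma_1\sigma_2$ the relations \eqref{e:relations} give
$$s\,\psi_2\psi_1\,s=\pm\,\sigma_2\psi_2(\sigma_1\psi_1\sigma_1)\sigma_2=\pm\,\sigma_2\psi_2\sigma_1\sigma_2=\pm\,\sigma_1(\sigma_2\psi_2\sigma_2)=\pm\, s\, .$$
So $sts=s$ for $t=\pm\psi_2\psi_1$ with a suitable sign, and $p=ts$ is an idempotent endomorphism of $\Pi$ of degree zero. Let $\kappa\in\overline\cT$ be its image. Since $p=ts$ and $s=sp$, the linear maps $\lambda(p)$ and $\lambda(s)$ have the same kernel. Now $\lambda(s)$ is multiplication by $\sigma\otimes\sigma$, which has rank one and does not annihilate $1\otimes1$. Therefore $\lambda(\kappa)$ is one-dimensional and is spanned by the image of $1\otimes1$. We let $\varepsilon$ be the composition of the unit $\id_\cJ\to\Pi$ with the projection $\Pi\to\kappa$, and we conclude by Lemma \ref{l:transport}.
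\end{proof}

Let $\fm$ be the kernel of $\lambda(\varepsilon)\colon R\to\lambda(\kappa)$. Then $R=\Bbbk\cdot1\oplus\fm$, and we have an exact sequence
\begin{equation}\label{e:wedge}
0\to\Bbbk\xrightarrow{(1,1)}R\oplus R\to (R\otimes R)/(\fm\otimes\fm)\to0\, ,
\end{equation}
whose second map sends $(r_1,r_2)$ to the class of $r_1\otimes1-1\otimes r_2$. For a saturated category $\cB$ we consider the functor
$$\Lambda=\id\otimes\lambda\otimes\lambda\colon\End(\cB)\otimes\cT\otimes\cT\to\End(\cB)\, .$$
It sends the object $I=\id_\cB\boxtimes\id_\cJ\boxtimes\id_\cJ$ to $\id_\cB\otimes R\otimes R$.

\begin{cor}\label{c:quotient}
If $\cB$ is a universal phantom, there is a morphism $\gamma\colon I\to\Gamma$ in $\End(\cB)\otimes\cT\otimes\cT$ such that $\Lambda(\gamma)$ is, up to an isomorphism of its target, the projection
$$\id_\cB\otimes R\otimes R\to\id_\cB\otimes(R\otimes R)/(\fm\otimes\fm)\, .$$
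\end{cor}
\begin{proof}
Let $n\to\id_\cJ$ be the fibre of $\varepsilon$ in $\overline\cT$. The functor $\lambda$ takes it to the inclusion $\fm\subset R$. Complete $n\boxtimes n\to\id_\cJ\boxtimes\id_\cJ$ to a triangle in $\overline\cT\otimes\overline\cT$, with second arrow $\bar\gamma\colon\id_\cJ\boxtimes\id_\cJ\to\overline\Gamma$. Then $(\lambda\otimes\lambda)(\bar\gamma)$ is the projection of $R\otimes R$ onto its quotient by $\fm\otimes\fm$. Since $\Lambda$ factors through $\id\otimes q\otimes q$, it is enough to apply Lemma \ref{l:lifting} to the localization $q\otimes q$ and to $\bar\gamma$.
\end{proof}

\subsection{Gluing two phantoms}
Let $\cW=\cV\otimes\cV\otimes\cU_1=\cU_{4m+1}$. Put $\cW_1=\cJ\otimes\cV$ and $\cW_2=\cV\otimes\cJ$, and consider the embeddings
$$\delta_1=\iota\otimes\id_\cV\otimes u_1\colon\cW_1\to\cW\, ,\qquad\delta_2=\id_\cV\otimes\iota\otimes u_2\colon\cW_2\to\cW\, .$$
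We regard $\delta_l$ as an object of $\cW_l^\op\otimes\cW\simeq\Fun(\cW_l,\cW)$. By Lemma \ref{l:transport}, Proposition \ref{p:augmentation} and \eqref{e:HHcube}, for $l=1,2$ we have
\begin{equation}\label{e:delta}
\RHom(\delta_l,\delta_l)\simeq R\, ,\qquad\RHom(\delta_l,S_\cW\delta_l)\simeq\HH_\bullet(\cW_l)=0\, .
\end{equation}

\begin{prop}\label{p:embedding}
Let $\cB$ be a universal phantom. There are a gluing $\cA$ of $\cA_1=\cB\otimes\cW_1^\op$ and $\cA_2=\cB\otimes\cW_2^\op$, and an embedding $E\colon\cB\to\cA\otimes\cW$ which satisfies \eqref{e:vanishing}.
\end{prop}
\begin{proof}
We first describe a family of gluing functors. For $K,K'\in\cT$ consider the functor
$$\Xi(K,K')=\iota K\otimes K'\iota^L\colon\cW_1\to\cW_2\, .$$
Identifying $\cW_l^\op$ with $\Fun(\cW_l,\Perf\Bbbk)$, composition with it gives a functor $\Xi(K,K')^\ast\colon\cW_2^\op\to\cW_1^\op$. The assignment $H\boxtimes K\boxtimes K'\mapsto H\otimes\Xi(K,K')^\ast$ defines a functor
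$$\End(\cB)\otimes\cT\otimes\cT\to\Fun(\cA_2,\cA_1)\, ,\qquad\Omega\mapsto G_\Omega\, .$$
We also write $G_\Omega$ for $G_\Omega\otimes\id_\cW$. We have $\delta_2\circ\Xi(K,K')=\iota K\otimes\iota K'\iota^L\otimes u_2$, so Lemma \ref{l:transport} and the equality $\RHom(u_1,u_2)=\Bbbk$ give a natural isomorphism
$$\RHom\big(\delta_1,\delta_2\circ\Xi(K,K')\big)\simeq\lambda(K)\otimes\lambda(K')\, .$$
By the universal property of the tensor product we obtain an isomorphism
\begin{equation}\label{e:cross}
\RHom\big(b\boxtimes\delta_1,G_\Omega(b'\boxtimes\delta_2)\big)\simeq\RHom\big(b,\Lambda(\Omega)b'\big)\, ,
\end{equation}
natural in $\Omega$ and in $b,b'\in\cB$.

Let $\theta\colon\delta_1\to\delta_2\circ\Xi(\id_\cJ,\id_\cJ)$ be the morphism corresponding to $1\otimes1\in R\otimes R$, and let $\gamma\colon I\to\Gamma$ be as in Corollary \ref{c:quotient}. We define $\cA$ to be the gluing along $G_\Gamma$, and we put
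$$Eb=(b\boxtimes\delta_1,\ b\boxtimes\delta_2,\ \varphi_b)\in\cA\otimes\cW\, ,$$
where $\varphi$ is the natural transformation
$$\varphi_b\colon b\boxtimes\delta_1\xrightarrow{\ \id\boxtimes\theta\ }G_I(b\boxtimes\delta_2)\xrightarrow{\ G_\gamma\ }G_\Gamma(b\boxtimes\delta_2)\, .$$

Let us prove that $E$ is fully faithful. Write $V=\RHom(b,b')$. By \eqref{e:gluing} and \eqref{e:delta}, the complex $\RHom(Eb,Eb')$ is the fibre of a map
$$\partial\colon V\otimes(R\oplus R)\to\RHom\big(b\boxtimes\delta_1,G_\Gamma(b'\boxtimes\delta_2)\big)\, .$$
As $G_\gamma$ is a natural transformation, $\partial$ is the composition of the analogous map $\partial_0$, formed with $G_I$ and $\id\boxtimes\theta$, and the map induced by $G_\gamma$. By \eqref{e:cross} the target of $\partial_0$ is $V\otimes R\otimes R$. An element $r\in R$ acts on $\delta_1$ through the first tensor factor and on $\delta_2$ through the second. Composing these two actions with $\theta$ gives $r\otimes1$ and $1\otimes r$ respectively, so that $\partial_0$ is the tensor product of $\id_V$ with the map
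$$(r_1,r_2)\mapsto r_1\otimes1-1\otimes r_2\, .$$
By \eqref{e:cross} and Corollary \ref{c:quotient}, the map induced by $G_\gamma$ is the projection onto $V\otimes(R\otimes R)/(\fm\otimes\fm)$. Now \eqref{e:wedge} shows that $\partial$ is surjective with kernel $V\otimes(1,1)$. Hence $\RHom(Eb,Eb')$ maps isomorphically onto this kernel. Since $E(f)$ is mapped to $f\otimes(1,1)$, the functor $E$ is fully faithful.

It remains to check \eqref{e:vanishing}. The object $Eb$ is an extension of the two objects $E_lb=b\boxtimes\delta_l$, viewed in the components $\cA_l\otimes\cW$ of $\cA\otimes\cW$. So it suffices to show that
$$\RHom\big(E_lb,(\id\otimes S_\cW)E_{l'}b'\big)=0\quad\text{for } l,l'\in\{1,2\}\, .$$
For $l=l'$ this is the second formula in \eqref{e:delta}. For $(l,l')=(2,1)$ it holds because $\id\otimes S_\cW$ preserves $\cA_1\otimes\cW$ and $\RHom(\cA_2\otimes\cW,\cA_1\otimes\cW)=0$. For $(l,l')=(1,2)$, note that $E_lb$ is the exterior product of an object of $\cA\otimes\cV\otimes\cV$ with $u_l$. The complex in question therefore has the tensor factor
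$$\RHom(u_1,S_{\cU_1}u_2)\simeq\RHom(u_2,u_1)^\ast=0\, ,$$
and the proof is finished.
\end{proof}

\begin{cor}\label{c:rational}
There is an integer $N_0\geq4m+1$ and an embedding $E\colon\cP\to\cU_{N_0}\otimes\cW$ which satisfies \eqref{e:vanishing}.
\end{cor}
\begin{proof}
Apply Proposition \ref{p:embedding} to $\cB=\cP$ over $\bbQ$. Both $\cA_1$ and $\cA_2$ embed in $\cU\otimes\cW^\op$, so $\cA$ embeds in a gluing of two copies of this category. That gluing has a full exceptional collection, and by Lemma \ref{l:cube} it embeds in $\cU_{N_0}$ for all large $N_0$. Full faithfulness and condition \eqref{e:vanishing} are preserved by embeddings of $\cA$ and by extension of scalars.
\end{proof}

\section{Products with Calabi-Yau manifolds}
From now on $\Bbbk=\bbC$, and $N_0$ is the integer given by Corollary \ref{c:rational}.

\subsection{Semiorthogonal decompositions of products}
Let $\Sigma$ be the blow-up of $\bbP^2$ at a point, with exceptional curve $C$. The pair $(\cO_\Sigma,\cO_\Sigma(C))$ is exceptional and $\RHom(\cO_\Sigma,\cO_\Sigma(C))=\bbC$, so it generates a subcategory equivalent to $\cU_1$.

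Let $Z=\Sigma^N\times Z_0$, where $N\geq2$ and $Z_0$ is a Fano manifold or a point, and let $C_a\subset Z$ be the preimage of $C$ under the $a$-th projection. Since $\cO_{Z_0}$ is exceptional, the line bundles $\cO_Z(\sum_{a\in A}C_a)$ with $A\subset\{1,\dots,N\}$ generate a subcategory of $D^b(Z)$ which we identify with $\cU_N$.

Let $j\colon X\hookrightarrow Z$ be a smooth anticanonical divisor, that is, a Calabi-Yau hypersurface of level $N$. Then $\omega_X\simeq\cO_X$ by adjunction. The Lefschetz hyperplane theorem shows that $X$ is connected and simply connected and that $H^i(X,\cO_X)=0$ for $0<i<\dim X$. If $Z_0=\bbP^r$, then $Z$ is toric and $-K_Z$ is very ample, so such divisors exist.

\begin{lem}\label{l:orthogonal}
There is a non-zero object $c\in D^b(X)$ such that $\RHom(j^\ast u,c)=0$ for all $u\in\cU_N$.
\end{lem}
\begin{proof}
Let $\ell\subset\Sigma$ be a line disjoint from $C$ and let $z$ be a point of $Z_0$. The subvariety $\ell^N\times\{z\}$ has dimension at least two, so its intersection with the ample divisor $X$ contains an irreducible curve. Let $\nu\colon D\to X$ be the normalization of this curve, and choose a line bundle $L$ of degree $g(D)-1$ on $D$ without cohomology. The generators of $\cU_N$ pull back to the trivial bundle on $D$. Hence $c=\nu_\ast L$ has the required property.
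\end{proof}

We shall use Orlov's theorem \cite[Theorem 4.15]{Or16}: if a proper category has a semiorthogonal decomposition whose components are admissible subcategories of derived categories of smooth projective varieties, then it is itself such a subcategory.

\begin{thm}\label{t:SOD}
Let $X$ be a Calabi-Yau hypersurface of level $N\geq N_0$, and let $\cB$ be a universal phantom which is admissible in the derived category of a smooth projective variety. Then there are a smooth projective variety $Y$ and an embedding
$$\Phi\colon\cB\to D^b(Y\times X)$$
whose image is an admissible subcategory not induced from $Y$. For $\cB=\cP$ one can take $Y=\Sigma^{N'}\times Z_0'$, where $N'\geq N_0$ and $Z_0'$ is any Fano manifold or a point.
\end{thm}
\begin{proof}
Let $E\colon\cB\to\cA\otimes\cW$ be given by Proposition \ref{p:embedding}. The two components of $\cA$ are admissible in $\cB\otimes\cW^\op$, and $\cW^\op\simeq\cW$ is admissible in $D^b(\Sigma^{4m+1})$. By Orlov's theorem there is an embedding $\alpha\colon\cA\to D^b(Y)$ for some $Y$. When $\cB=\cP$ we take instead the embedding $E$ of Corollary \ref{c:rational}, and we let $\alpha$ be the inclusion $\cU_{N_0}\subset\cU_{N'}\subset D^b(\Sigma^{N'}\times Z_0')$.

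Let $w$ be the inclusion $\cW\subset\cU_N\subset D^b(Z)$. By Proposition \ref{p:restriction}, the functor
$$\Phi=(\alpha\otimes j^\ast w)\circ E$$
is an embedding, and its image is admissible because $\cB$ is saturated.

Let $c$ be as in Lemma \ref{l:orthogonal}. The image of $\Phi$ lies in the thick subcategory generated by the objects $y'\boxtimes j^\ast u$ with $y'\in D^b(Y)$ and $u\in\cU_N$. Hence $\RHom(\Phi b,y\boxtimes c)=0$ for all $b\in\cB$ and $y\in D^b(Y)$. Suppose that $\Phi(\cB)=\cB_0\otimes D^b(X)$. Then $\cB_0$ contains a non-zero object $y$, and $y\boxtimes c$ is a non-zero object of $\Phi(\cB)$ orthogonal to itself. This is a contradiction.
\end{proof}

\subsection{Autoequivalences of products}
Seidel and Thomas \cite{ST01} observed that an exceptional object restricts to a spherical object on an anticanonical divisor. We need the following generalization, which is proved in \cite[Section 1.2, Proposition 1.1 and Theorem 1]{Add16} and rests on the theory of spherical functors of Rouquier and Anno.

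\begin{prop}\label{p:twist}
Let $h\colon D\hookrightarrow M$ be a smooth anticanonical divisor and let $\Phi\colon\cB\to D^b(M)$ be the inclusion of an admissible subcategory. Put $F=h^\ast\Phi$. Then the cone of the unit $\id_\cB\to F^RF$ is $S_\cB[-\dim D]$, and the cone of the counit $FF^R\to\id$ is an autoequivalence of $D^b(D)$.\qed
\end{prop}

By Orlov's representability theorem \cite{Or97}, an exact autoequivalence of the derived category of a variety has a kernel, which is unique up to isomorphism. So we may go on identifying autoequivalences with their kernels.

\begin{thm}\label{t:Aut}
Let $X$ and $X'$ be Calabi-Yau hypersurfaces of level at least $N_0$. There is an autoequivalence $T$ of $D^b(X'\times X)$ with the following properties.
\begin{enumerate}
\item The kernel of $T$ has the same class in K-theory as the structure sheaf of the diagonal. In particular, $T$ acts trivially on K-theory and on cohomology.
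\item For $k\neq0$, the power $T^k$ is not of the form $T'\otimes T''$ with $T'\in\Aut D^b(X')$ and $T''\in\Aut D^b(X)$.
\end{enumerate}
Consequently the exterior products form a subgroup of infinite index in $\Aut D^b(X'\times X)$. When $X'=X$, the index remains infinite after adjoining the exchange of the factors.
\end{thm}
\begin{proof}
Let $j'\colon X'\hookrightarrow Z'=\Sigma^{N'}\times Z_0'$ be the inclusion, and let $\Phi\colon\cP\to D^b(Z'\times X)$ be the embedding constructed in Theorem \ref{t:SOD}. As $\omega_X$ is trivial, $X'\times X$ is an anticanonical divisor in $Z'\times X$. Let $F\colon\cP\to D^b(X'\times X)$ be the composition of $\Phi$ with restriction. By Proposition \ref{p:twist}, the triangle
$$FF^R\to\id\xrightarrow{\ \eta\ }T$$
defines an autoequivalence $T$. The class of $FF^R$ is the image of $[\id_\cP]=0$ under the exact functor $K\mapsto FKF^R$, which proves (1).

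Observe that $F\neq0$. Otherwise $S_\cP$ would be a shift of the identity by Proposition \ref{p:twist}, and this is impossible since $\HH_\bullet(\cP)=0$ and $\HH^\bullet(\cP)\neq0$.

Let $c\in D^b(X)$ and $c'\in D^b(X')$ be given by Lemma \ref{l:orthogonal}. The image of $F$ lies in the thick subcategory generated by the objects $j'^\ast u'\boxtimes j^\ast u$ with $u'\in\cU_{N'}$ and $u\in\cU_N$. Hence $F^R$ annihilates all objects of the form $y'\boxtimes c$ or $c'\boxtimes y$, and $\eta$ is invertible on them. For $k>0$ the same is then true of the composition
$$\eta_k\colon\id\xrightarrow{\ \eta\ }T\xrightarrow{\ T\eta\ }T^2\to\dots\to T^k\, .$$

To prove (2) we may assume $k>0$. Suppose that $T^k\simeq T'\otimes T''$. Then $\eta_k$ gives an isomorphism of functors $(-)\boxtimes c\simeq T'(-)\boxtimes T''c$. Applying $\RHom(c,-)$ in the second factor, we get an isomorphism
$$\id\otimes\RHom(c,c)\simeq T'\otimes\RHom(c,T''c)$$
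of non-zero objects in the Krull-Schmidt category $D^b(X'\times X')$. The kernel of an autoequivalence is indecomposable, because its ring of endomorphisms is $\HH^0(X')=\bbC$. Thus $T'$ is a shift of the identity. Using $c'$ we see that the same holds for $T''$. So $T^k$ is a shift, and as it fixes the non-zero bounded complex $c'\boxtimes c$, we have $T^k\simeq\id$.

Now $\eta_k$ is a non-zero element of $\HH^0(X'\times X)=\bbC$, so it is invertible. It follows that $\eta$ is a split monomorphism, and since the kernel of $T$ is indecomposable, $\eta$ is an isomorphism. Then $FF^R=0$. As $F$ is a direct summand of $FF^RF$, this gives $F=0$, a contradiction.

By (2), the powers of $T$ lie in distinct cosets of the subgroup of exterior products. When $X'=X$, the exchange of the factors is an involution which normalizes this subgroup, so adjoining it divides the index by at most two.
\end{proof}

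\end{document}
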